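\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{exmp}[subsection]{Example}
\numberwithin{equation}{section}

\newcommand\RRR{\mathbb{R}}
\newcommand\Orb{\mathcal{O}}
\newcommand\OrbH{\widehat{\mathcal{O}}}
\newcommand\NN{\mathcal{N}}
\newcommand\UU{\mathcal{U}}
\newcommand\VV{\mathcal{V}}
\newcommand\WW{\mathcal{W}}
\newcommand\BB{\mathcal{B}}
\newcommand\ZZ{\mathcal{Z}}
\newcommand\eps{\varepsilon}
\newcommand\bom{\bar\omega}
\newcommand\bpsi{\bar\psi}
\newcommand\baf{\bar f}

\title[Steady flows on orbits of Morse functions]{Steady Euler flows \\ on orbits of Morse functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

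\begin{document}

\begin{abstract}
Let $M$ be a smooth compact planar domain and $\bom$ the vorticity of a non-degenerate steady flow of an ideal fluid in $M$.
The group of area preserving diffeomorphisms of $M$ acts on vorticities.
Arnold's variational principle suggests that every orbit passing near $\bom$ carries exactly one steady flow close to $\bom$.
Choffrut and \v{S}ver\'ak proved this for flows in an annulus without stagnation points.

We settle the question for all $M$ when $\bom$ is a generic Morse function.
The answer is positive if and only if $\bom$ has no saddles.
If there are $n\geq1$ saddles, then the functions whose orbits under area preserving \emph{homeomorphisms} carry a steady flow close to $\bom$ form a submanifold of codimension $2n$.
This steady flow is unique and its vorticity is of class $C^1$, but generically it is not of class $C^{1,\alpha}$ for any $\alpha>0$.
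\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

The vorticity of a planar ideal fluid is transported by area preserving diffeomorphisms, so each solution of the Euler equations stays on one orbit of the group of these diffeomorphisms.
V.~I.~Arnold~\cite{Arnold,ArnoldKhesin} showed that the steady solutions are the critical points of the kinetic energy restricted to the orbits.
For a finite-dimensional Lie group, a non-degenerate critical point on a regular coadjoint orbit persists on all neighbouring orbits.
This leads to the following problem:
\emph{does every orbit passing near a non-degenerate steady flow carry exactly one steady flow close to it?}

A.~Choffrut and V.~\v{S}ver\'ak~\cite{CS} gave a positive answer, by the Nash--Moser method, for flows in an annulus without stagnation points.
In every other bounded domain stagnation points are unavoidable, and for flows that have them the problem has, to our knowledge, remained open.
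We solve it here for flows whose vorticity is a generic Morse function.
The approach comes from S.~Maksymenko's work~\cite{Maks} on stabilizers and orbits of Morse functions.

Let $M\subset\RRR^2$ be a compact connected domain with smooth boundary.
Denote by $B_0$ the outer component of $\partial M$ and by $B_1,\ldots,B_b$ the inner ones.
Let $C^k_\partial$ be the space of $C^k$ functions on $M$ that are constant on each $B_j$.
Fix real numbers $\gamma_1,\ldots,\gamma_b$, the circulations around the holes.
Then a vorticity $\zeta\in L^2(M)$ has a unique \emph{stream function} $\psi_\zeta$, defined by
$$
\Delta\psi_\zeta=\zeta,\quad \psi_\zeta|_{B_0}=0,\quad
\psi_\zeta|_{B_j}=\mathrm{const},\quad \oint_{B_j}\partial_\nu\psi_\zeta=\gamma_j \quad (1\leq j\leq b).
$$
We have $\psi_\zeta=\psi_0+G\zeta$, where the linear operator $G$ solves the same problem with all $\gamma_j=0$.
By the standard elliptic estimates~\cite{GT}, $G$ is bounded from $C^{\alpha}$ to $C^{2,\alpha}$ for $0<\alpha<1$, and from $L^4$ to $W^{2,4}$.
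In particular, $G:L^4\to C^1$ is compact.

For $f\in C^2_\partial$ let $\Phi^f_t$ be the flow of the vector field $\nabla^\perp f=(-f_y,f_x)$.
A continuous function $\zeta$ is called \emph{steady} if $\psi_\zeta\in C^2$ and $\zeta$ is constant on the trajectories of $\nabla^\perp\psi_\zeta$.
This means that $\nabla^\perp\psi_\zeta$ is a $C^1$ solution of the stationary Euler equations.
A component of $\partial M$ without stagnation points is a trajectory.
Therefore we only consider orbits of functions that are constant on each $B_j$.

The \emph{orbit} $\Orb(\omega)$ of $\omega\in C^\infty_\partial$ consists of the functions $\omega\circ h$, where $h$ is a diffeomorphism of $M$ preserving area, orientation, and each $B_j$.
Allowing $h$ to be a homeomorphism with the same properties we get a larger orbit $\OrbH(\omega)$.

\begin{defn}\label{defn:nondeg}
Let $\bom\in C^\infty_\partial$ and $\bpsi=\psi_{\bom}$.
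We call $\bom$ a \emph{non-degenerate Morse steady flow} if the following conditions hold:

(i) the critical points of $\bom$ are non-degenerate, lie in the interior of $M$, and have pairwise distinct critical values;

(ii) $\nabla\bom=q\nabla\bpsi$ for a smooth nowhere vanishing function $q$;

(iii) the operator $1-K$ is injective on $L^2(M)$, where
$$K=q\,(1-P)\,G$$
and $P$ is the time average along the closed trajectories of $\nabla^\perp\bpsi$.
\end{defn}

Condition (ii) implies that $\bom$ is steady and that $q$ is constant on trajectories.
Condition (iii) is the transversality of the orbit and the set of steady flows.
Indeed, a tangent vector $\zeta$ to the orbit satisfies $P\zeta=0$, the linearized steady equation says that $\zeta-qG\zeta$ is constant on trajectories, and together these mean $\zeta=K\zeta$.
Notice that $P$ is an orthogonal projection commuting with $q$.
So for $\varphi=G\zeta$ the equality $\zeta=K\zeta$ gives
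$$\int_M|\nabla\varphi|^2+q\,(\varphi-P\varphi)^2=0.$$
Hence (iii) is automatic when this quadratic form is positive definite, for instance in Arnold's stable case $q>0$.

From now on $\bom$ is a non-degenerate Morse steady flow and $n$ is the number of its saddles.
By the Poincar\'e--Hopf theorem it has $n+1-b$ local extrema.
Our results are the following three theorems, each accompanied by an outline of its proof.

\begin{thm}\label{th:no-saddles}
Suppose that $n=0$, so $M$ is a disk or an annulus.
Then there are neighbourhoods $\UU$ of $\bom$ and $\VV$ of $\bpsi$ in $C^2_\partial$ with the following property.
For every smooth $\omega\in\UU$ the set $\OrbH(\omega)$ contains exactly one steady function $\sigma(\omega)$ whose stream function belongs to $\VV$.
This function is smooth, lies in $\Orb(\omega)$, and depends continuously on $\omega$ in the $C^\infty$ topology.

In particular, $\bom$ has a neighbourhood $\WW$ in $C^\infty_\partial$ such that every orbit meeting $\WW$ has exactly one steady point in $\WW$.
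\end{thm}

For the annulus this is essentially the theorem of~\cite{CS}, although we do not need the invertibility of $\Delta-q$ assumed there.
The new case is the disk.

The first step of the proof removes the unknown map $h$ from the problem.
The main tool of~\cite{Maks} is that a diffeomorphism preserving the level curves of a Morse function is locally a \emph{shift} $x\mapsto\Phi_{a(x)}(x)$ along the trajectories of a flow.
Shift functions, unlike diffeomorphisms, can be interpolated along the edges of the Kronrod--Reeb graph.
In this way we show that a steady function lies on the orbit of $\omega$ as soon as its level curves bound the right areas.
What remains is a scalar equation for $\zeta$, which we solve by a contraction argument.
Smoothness at the stagnation point is then established separately.

\begin{thm}\label{th:saddles}
Suppose that $n\geq1$.
Then there are neighbourhoods $\UU$ of $\bom$ and $\VV$ of $\bpsi$ in $C^2_\partial$ and a $C^1$ submersion $\Xi:\UU\to\RRR^{2n}$ with $\Xi(\bom)=0$ such that the following statements hold.

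{\rm(1)} For smooth $\omega\in\UU$, the set $\OrbH(\omega)$ contains a steady function with stream function in $\VV$ if and only if $\Xi(\omega)=0$.

{\rm(2)} This steady function $\sigma(\omega)$ is unique.
It is of class $C^1$ on $M$ and of class $C^\infty$ outside the separatrices of its saddles.

{\rm(3)} The set $\ZZ=\Xi^{-1}(0)\cap C^\infty_\partial$ is a closed $C^1$ submanifold of codimension $2n$ in $\UU\cap C^\infty_\partial$.
In particular, it is nowhere dense.
\end{thm}

The number $2n$ has a simple meaning.
The separatrix of a saddle consists of two loops, and the areas inside these loops are invariants of the orbit.
But the stream function, which is determined by the vorticity, has its own loops, and in a steady flow the two collections of areas must agree.
We follow the scheme for orbits of finite codimension due to F.~Sergeraert~\cite{Sergeraert} and developed in the appendix of~\cite{Maks}.
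We add to the equation a linear combination of $2n$ fixed smooth functions and solve the new equation for all $\omega$.
The coefficients of this combination are the components of $\Xi(\omega)$.

\begin{thm}\label{th:sharp}
Suppose that $n\geq1$.
There is a subset of $\ZZ$, open and dense in the $C^\infty$ topology, on which $\sigma(\omega)\notin C^{1,\alpha}(M)$ for every $\alpha>0$.
For such $\omega$ the orbit $\Orb(\omega)$ contains no steady function with stream function in $\VV$.
\end{thm}

Here the obstruction is the constant term in the logarithmic expansion of the period near a separatrix.
If $\sigma(\omega)\in C^{1,\alpha}$, then this term, suitably normalized, is the same for $\omega$ and for the stream function.
We perturb $\omega$ so that the first of these numbers changes much more than the second.

Thus the problem has a positive answer near $\bom$ if and only if $n=0$.
In a domain with two or more holes it has a negative answer near every flow of Definition~\ref{defn:nondeg}, including the stable ones.

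\begin{exmp}
Let $k_0$ be the decaying modified Bessel function of order zero, $p=(1,0)$, and $\bom(w)=k_0(|w-p|)+k_0(|w+p|)$.
Then $\Delta\bom=\bom$ outside $\pm p$.
Since $k_0'<0<k_0''$, the origin is the only critical point of $\bom$, and it is a non-degenerate saddle.
For $0<c<\bom(0)<c'$ the set $M=\{c\leq\bom\leq c'\}$ is a disk with two holes.
With the circulations of $\bpsi=\bom-c$ we obtain a non-degenerate Morse steady flow having $q=1$ and $n=1$.
\end{exmp}

\begin{rem}
Persistence of steady flows under deformations of the \emph{domain} was studied in~\cite{WV,CDG}, assuming a bound on the periods of trajectories which excludes saddles.
Analytic steady flows with one elliptic stagnation point are parametrized in~\cite{Danielski}.
T.~Elgindi and Y.~Huang~\cite{EH} recently constructed smooth steady flows near Morse ones whose vorticity is not a single-valued function of the stream function.
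Orbits without steady flows, for reasons independent of the metric, were found by V.~Ginzburg and B.~Khesin~\cite{GK}.
A.~Izosimov and B.~Khesin~\cite{IK} characterized the orbits carrying a steady flow for \emph{some} metric, whereas our metric is fixed.
The variational method of G.~Burton~\cite{Burton} gives steady flows among all measurable rearrangements of $\omega$, but does not preserve the topology of level sets.
Our statements are local: they say nothing about steady flows whose stream functions lie outside $\VV$.
\end{rem}

Section~\ref{sect:graph} contains estimates for periods and areas, and defines the rearrangement of one function along the level curves of another.
In Section~\ref{sect:shifts} we use shifts along trajectories to reduce the problem to a scalar equation, and in Section~\ref{sect:equation} we solve its corrected version.
Theorems~\ref{th:no-saddles} and~\ref{th:saddles} are deduced in Section~\ref{sect:proof12}, and Theorem~\ref{th:sharp} in Section~\ref{sect:proof3}.
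The smoothness of solutions is proved in the Appendix, which depends only on Section~\ref{sect:graph}.

\section{Periods and areas}\label{sect:graph}

Let $\eps=\pm1$ be the sign of $q$.
Put $\baf=\eps\bpsi$ and $f_\zeta=\eps\psi_\zeta$.
Then $\nabla\bom=|q|\nabla\baf$.
So $\baf$ is a Morse function with the same critical points and the same components of level sets as $\bom$, and the two functions increase in the same direction.

Let $\NN'$ and $\NN''$ be small open balls in $C^2_\partial$ centered at $\baf$ and $\bom$ respectively, and let $\NN=\NN'\cup\NN''$.
The critical points of $f\in\NN$ are non-degenerate, correspond bijectively to those of $\bom$, and are $C^1$ functions of $f$.
We write $X\asymp Y$ if $X/Y$ lies between two positive constants.
Unless a H\"older norm is involved, constants are uniform in $f\in\NN$.

\subsection{Passage near a saddle}\label{subsect:saddle}
Let $z$ be a saddle of $f\in\NN$ and $\lambda=\lambda_f=|\det D^2f(z)|^{1/2}$.
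Choose affine area preserving coordinates $w=(x,y)$ centered at $z$, depending smoothly on $z$ and $D^2f(z)$, in which
$$f=f(z)+\tfrac{\lambda}{2}(x^2-y^2)+r(w)$$
and the $2$-jet of $r$ at $0$ vanishes.
We fix a small $\rho>0$ and shrink $\NN$ so that $|D^2r|\leq\lambda/100$ for $|w|\leq3\rho$.
Let $\Pi=\{|x|\leq2\rho,\ |y|\leq\rho\}$.

\begin{lem}\label{lm:saddle}
For small $s\geq0$ the set $\{f=f(z)+s\}\cap\Pi$ consists of two graphs $x=x_\pm(y,s)$.
Let $t_\pm(s)$, $s>0$, be the time that $\Phi^f$ spends on them.

{\rm(1)} We have $t_\pm(s)\asymp\log(1/s)$.
The integral of $|w|$ with respect to time over the part of a graph with $|w|\leq\delta$ is at most $C\delta$, for all small $s\geq0$.

{\rm(2)} If $f\in C^{2,\alpha}$, $0<\alpha<1$, then
$$\lambda\,t_\pm(s)=\log(2\lambda\rho^2/s)+I_\pm(f)+o(1)\quad\text{as }s\to0,$$
where
$$I_\pm(f)=\int_{-\rho}^{\rho}\Bigl(\frac{\lambda}{|f_x(x_\pm(y,0),y)|}-\frac1{|y|}\Bigr)dy.$$
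The integrand is $O(|y|^{\alpha-1})$, uniformly on sets bounded in $C^{2,\alpha}$.

For $s\leq0$ the same holds with $|s|$ in place of $s$ and with $x,y$ interchanged.
\end{lem}
\begin{proof}
We have $|\nabla r|\leq\lambda|w|/100$ and $|r|\leq\lambda|w|^2/200$.
Hence $f\leq f(z)$ for $|x|\leq|y|/2$, while $f>f(z)+\lambda\rho^2$ on the sides $|x|=2\rho$.
For $|x|\geq|y|/2$ the derivative $f_x$ has the sign of $x$ and $|f_x|\asymp|w|$.
This gives the two graphs.
On them
\begin{equation}\label{equ:graph}
x^2=y^2+2s/\lambda-2r/\lambda,
\end{equation}
so $|f_x|\asymp|w|\asymp(y^2+s)^{1/2}$.
The element of time is $|dy|/|f_x|$, and (1) follows.

If $f\in C^{2,\alpha}$, then $r=O(|w|^{2+\alpha})$ and $\nabla r=O(|w|^{1+\alpha})$.
By~\eqref{equ:graph},
$$\lambda/|f_x|-(y^2+2s/\lambda)^{-1/2}=O(|w|^{\alpha-1})=O(|y|^{\alpha-1}).$$
The integral of $(y^2+2s/\lambda)^{-1/2}$ over $[-\rho,\rho]$ equals $\log(2\lambda\rho^2/s)+o(1)$.
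Now (2) follows by dominated convergence.
\end{proof}

\subsection{The Kronrod--Reeb graph}
Let $\Gamma$ be the space of connected components of the level sets of $\bom$.
Since $M$ is planar, $\Gamma$ is a tree.
Its vertices are the components of $\partial M$, the local extrema, and the components containing saddles.
By (i) each of the latter is a figure eight.
We call it a \emph{separatrix}, and its two halves \emph{loops}.

If $\NN$ is small, then every $f\in\NN$ has the same graph $\Gamma$, and its loops correspond to those of $\bom$.
This follows from Lemma~\ref{lm:saddle} near the saddles, from convexity of $\pm f$ near the extrema, and from the implicit function theorem elsewhere.
An edge $e$ of $\Gamma$ corresponds to an open annulus $M_e(f)$ filled with closed trajectories of $\Phi^f$.
Let $m_e(f)$ be its area.
For $x\in M_e(f)$ put
$$a_f(x)=\mathrm{area}\,\{y\in M_e(f) \mid f(y)<f(x)\},\qquad \theta_f(x)=a_f(x)/m_e(f).$$
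The period of the trajectory of $x$ and the average of a function $\varphi$ over it are
$$T_f(x)=\oint\frac{dl}{|\nabla f|},\qquad P_f\varphi(x)=\frac1{T_f(x)}\oint\frac{\varphi\,dl}{|\nabla f|}.$$
By the coarea formula, $da_f=T_f\,df$.

\begin{lem}\label{lm:periods}
For every edge $e$ there is a function $W_e\geq1$ on $(0,1)$ such that $T_f\asymp W_e\circ\theta_f$ on $M_e(f)$ for all $f\in\NN$.
At a boundary component or an extremum, $T_f$ has a finite positive limit.
\end{lem}
\begin{proof}
In polar coordinates $(r,\vartheta)$ centered at an extremum, $T_f=\oint r\,d\vartheta/|f_r|$.
Here $|f_r|\asymp r$, and $f_r/r$ converges uniformly as $r\to0$.
So $T_f\asymp1$ near an extremum, and $T_f$ has a limit there.
Away from the critical components $T_f$ is continuous up to $\partial M$ and $T_f\asymp1$.

On the level $f(z)+s$ near a separatrix, $T_f\asymp\log(1/|s|)$ by Lemma~\ref{lm:saddle}.
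The area $a$ between this trajectory and the separatrix satisfies $a\asymp|s|\log(1/|s|)$, whence $T_f\asymp\log(1/a)$.
So we can take
$$W_e(\theta)=1+k_-\log\frac1\theta+k_+\log\frac1{1-\theta},$$
where $k_\pm=1$ if the corresponding end of $e$ is a separatrix, and $k_\pm=0$ otherwise.
\end{proof}

Every loop is a Jordan curve in $\RRR^2$.
Let $L(f)\in\RRR^{2n}$ be the vector of areas enclosed by the $2n$ loops of $f$.
For $n=0$ all terms involving $L$ below are absent.

\begin{lem}\label{lm:areas}
{\rm(1)} The vectors $L(f)$ and $(m_e(f))_e$ are affine functions of each other, with coefficients independent of $f$.

{\rm(2)} The map $L:\NN\to\RRR^{2n}$ is of class $C^1$, and
\begin{equation}\label{equ:dL}
dL_f(\varphi)_i=\pm\oint\frac{\varphi(z)-\varphi}{|\nabla f|}\,dl,
\end{equation}
where the integral is taken over the $i$-th loop and $z$ is its saddle.
The right-hand side is continuous in $(f,\varphi)\in\NN\times C^1$ and is bounded by $C\|\varphi\|_{C^1}$.

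{\rm(3)} There are constant vectors $\ell_e,\mu_e\in\RRR^{2n}$ such that the derivatives of $a_f(x)$ and of $m_e(f)$ in a direction $\varphi\in C^2_\partial$ are respectively
$$T_f(x)\,(\varphi-P_f\varphi)(x)+\ell_e\cdot dL_f(\varphi)\qquad\text{and}\qquad\mu_e\cdot dL_f(\varphi).$$
\end{lem}
\begin{proof}
(1) Let $A_f(x)$ be the area enclosed in $\RRR^2$ by the trajectory of $x\in M_e(f)$.
At an end of $e$ it tends to $0$, to the area enclosed by some $B_j$, to some $L_i(f)$, or to some $L_i(f)\pm L_j(f)$.
The number $m_e(f)$ is the difference of two such limits.
Conversely, the interior of a loop is, up to a null set, the union of a fixed collection of holes and annuli $M_e(f)$.

(2) Exactly one of the three edges at $z$ is adjacent to the $i$-th loop alone.
Let $L_i^s(f)$ be the area enclosed by the trajectory of this edge on the level $f(z)+s$.
When $f$ moves in the direction $\varphi$, the critical value has derivative $\varphi(z)$.
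Hence this curve moves with normal velocity $(\varphi(z)-\varphi)/|\nabla f|$, and the derivative of $L_i^s$ is the integral~\eqref{equ:dL} taken over it.

By Lemma~\ref{lm:saddle}, the part of this integral within distance $\delta$ of $z$ is at most $C\delta\|\varphi\|_{C^1}$.
The rest of the curve depends continuously on $(s,f)$.
So the integral is bounded by $C\|\varphi\|_{C^1}$ and is continuous in $(s,f,\varphi)$ up to $s=0$.
Letting $s\to0$ we obtain~\eqref{equ:dL} as a directional derivative.
Since the embedding $C^2\subset C^1$ is compact, $f\mapsto dL_f$ is continuous in the operator norm on $C^2_\partial$.

(3) By the proof of (1), $a_f(x)$ is the sum of $\pm A_f(x)$ and an affine function of $L(f)$.
The trajectory of $x$ moves in the direction of $\nabla f$ with velocity $(\varphi(x)-\varphi)/|\nabla f|$.
Integrating this velocity gives the first formula.
The second one follows from (1).
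\end{proof}

\subsection{Rearrangement along level curves}
For $g\in\NN''$ write $g=g_e^*\circ\theta_g$ on $M_e(g)$.
The function $g^*_e$ is continuous on $[0,1]$, and its derivative on $(0,1)$ is $m_e(g)/T_g$.
For $f\in\NN'$ define
$$R(f,g)=g_e^*\circ\theta_f\quad\text{on }M_e(f).$$
This function extends continuously to $M$, taking at each vertex of $\Gamma$ the value of $g$ at the same vertex.
Clearly $R(\baf,\bom)=\bom$.
Prescribing a profile as a function of the enclosed area is a classical device in plasma physics, see~\cite{GHS}.

We say that trajectories in $M_e(f)$ and $M_e(g)$ \emph{correspond} if $\theta_f=\theta_g$ on them.
In the formulas below, $T_g$ and $P_gv$ are transferred to $M_e(f)$ by this correspondence.
Put
$$Q=\frac{m_e(g)}{m_e(f)}\cdot\frac{T_f}{T_g},\qquad Y=\frac{\ell_e-\theta_f\,\mu_e}{T_g}.$$
By Lemma~\ref{lm:periods}, $Q\asymp1$ and $Y$ is uniformly bounded.
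For $\varphi,v\in C^1(M)$ define a function on the union of the annuli $M_e(f)$ by
\begin{multline}\label{equ:DR}
DR_{f,g}(\varphi,v)=Q\,(\varphi-P_f\varphi)+P_gv \\
+Y\cdot\Bigl(\frac{m_e(g)}{m_e(f)}\,dL_f(\varphi)-dL_g(v)\Bigr).
\end{multline}

\begin{prop}\label{pr:R}
{\rm(1)} $R(f,g)$ is Lipschitz and $\nabla R(f,g)=Q\nabla f$ almost everywhere.
In particular, $\|\nabla R(f,g)\|_\infty\leq\Lambda$ for a constant $\Lambda$.

{\rm(2)} The map $DR:\NN'\times\NN''\times C^1\times C^1\to L^4$ is continuous, and
\begin{equation}\label{equ:DR-bound}
\|DR_{f,g}(\varphi,v)\|_\infty\leq C\bigl(\|\varphi\|_{C^1}+\|v\|_\infty+|dL_g(v)|\bigr).
\end{equation}

{\rm(3)} If $f_t=f_0+t\varphi\in\NN'$ and $g_t=g_0+tv\in\NN''$ for $0\leq t\leq1$, then
$$R(f_1,g_1)-R(f_0,g_0)=\int_0^1DR_{f_t,g_t}(\varphi,v)\,dt.$$
\end{prop}
\begin{proof}
(1) On $M_e(f)$ the formula is the chain rule.
The function $R(f,g)$ is continuous, and the complement of the annuli is a finite union of points and $C^1$ arcs of finite length.
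Hence $R(f,g)$ is Lipschitz.

(2) The bound follows from Lemmas~\ref{lm:periods} and~\ref{lm:areas}.
At a fixed point of $M_e(f)$ all terms of~\eqref{equ:DR} are continuous in $(f,g,\varphi,v)$.
Continuity in $L^4$ follows by bounded convergence.

(3) Suppose that $x\in M_e(f_t)$.
The level $R=R(f_t,g_t)(x)$ of $g_t$ is determined by $a_{g_t}/m_e(g_t)=a_{f_t}(x)/m_e(f_t)$.
Differentiating by Lemma~\ref{lm:areas} and omitting the index $t$, we get
$$
\frac{T_g(\dot R-P_gv)+T_gY\cdot dL_g(v)}{m_e(g)}=
\frac{T_f(\varphi-P_f\varphi)+T_gY\cdot dL_f(\varphi)}{m_e(f)}.
$$
Thus $\dot R=DR_{f,g}(\varphi,v)(x)$.

It remains to treat the moments when a separatrix passes through $x$.
The functions $R(f_t,g_t)$ are equicontinuous by (1), and for each $t_0$ they are continuous in $t$ at $t_0$ on a dense set of points.
So they are continuous in $t$ at every point.
The pairs $(t,x)$ with $x$ a non-critical point of a separatrix of $f_t$ form a $C^1$ surface, and the critical points of $f_t$ sweep out a null set in $M$.
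Apply Sard's theorem to the projection of this surface to $M$.
We see that for almost every $x$ there are at most countably many $t$ for which $x$ lies in none of the annuli $M_e(f_t)$.
A continuous function of $t$ with bounded derivative outside a countable set is the integral of this derivative.
\end{proof}

\section{Shifts along trajectories}\label{sect:shifts}

Fix $\delta_0>0$ such that distinct critical values of $\bom$ differ by more than $3\delta_0$.
We assume $\NN$ to be so small that the following holds for every critical point $z$ of $\bom$.
If $z_f$ and $z_g$ are the corresponding critical points of $f\in\NN'$ and $g\in\NN''$, then $\bom(z_f)$ and $g(z_g)$ are within $\delta_0$ of $\bom(z)$.

\begin{prop}\label{pr:orbit}
Let $\omega\in\NN''$ be smooth.
Let $\zeta$ be continuous, with $f=f_\zeta\in\NN'$ and $\|\zeta-\bom\|_\infty<\delta_0$.
Then $\zeta$ is a steady element of $\OrbH(\omega)$ if and only if
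\begin{equation}\label{equ:orbit}
\zeta=R(f,\omega)\qquad\text{and}\qquad L(f)=L(\omega).
\end{equation}
In this case $\zeta$ is of class $C^1$, and is smooth outside the separatrices of $f$.
If in addition $n=0$, then $\zeta\in\Orb(\omega)$.
\end{prop}

Smooth Morse functions are classified up to area preserving diffeomorphisms by their graphs equipped with areas, see~\cite{DMT,IKM}.
We cannot use this classification, since $\zeta$ need not be of class $C^2$.

\begin{proof}
\emph{Necessity.}
Let $\zeta=\omega\circ h$ be steady.
By continuity $\zeta$ is constant on the components of level sets of $f$.
So $h$ maps each of them into a component of a level set of $\omega$.
A figure eight embeds neither into a circle nor into a proper subset of a figure eight.
Hence $h$ maps the $n$ separatrices of $f$ onto the $n$ separatrices of $\omega$.
Since $h$ is injective, every closed trajectory of $\Phi^f$ then goes into, and therefore onto, a closed trajectory of $\Phi^\omega$.
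The finitely many remaining points are the extrema.

Thus $h$ induces an automorphism of $\Gamma$.
It fixes the boundary vertices by assumption.
It fixes the other vertices as well, since $\omega(h(z_f))=\zeta(z_f)$ is within $2\delta_0$ of $\bom(z)$.
As $\Gamma$ is a tree, $h(M_e(f))=M_e(\omega)$ for all $e$.
But $h$ preserves area, so $m_e(f)=m_e(\omega)$ and $\theta_\omega\circ h=\theta_f$.
This gives~\eqref{equ:orbit}.

\smallskip
\emph{Sufficiency.}
Suppose that~\eqref{equ:orbit} holds.
Then $\zeta$ is steady and Lipschitz, so $f\in C^{2,\alpha}$ for all $\alpha<1$.
By Proposition~\ref{pr:smooth} of the Appendix, $f$ and $\zeta$ are smooth outside the separatrices.

Since $m_e(f)=m_e(\omega)$, we have $Q=T_f/T_\omega$.
By Lemma~\ref{lm:periods}, $Q$ has positive limits at the extrema and at $\partial M$.
Consider an edge adjacent to $k$ loops of a separatrix, $k\in\{1,2\}$, and let $a$ be the area between a trajectory and this separatrix.
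By Lemma~\ref{lm:saddle}(2), $T_f\sim k\lambda_f^{-1}\log(1/a)$ as $a\to0$.
The same holds for $\omega$ with the same $a$.
Therefore
\begin{equation}\label{equ:Q-limit}
Q\to\lambda_\omega/\lambda_f
\end{equation}
along all three edges.
So $Q$ is continuous and positive on $M$, and $\zeta\in C^1$.

The field $\nabla^\perp\zeta=Q\nabla^\perp f$ generates the continuous flow of shifts
$$\Psi_t(x)=\Phi^f_{tQ(x)}(x).$$
Write $\Omega_t=\Phi_t^\omega$.
The periods of $\Psi$ are $T_f/Q=T_\omega$, so corresponding trajectories of $\Psi$ and $\Omega$ have equal periods.
By a \emph{conjugacy} over a connected subset of $\Gamma$ we mean a homeomorphism $h$ between its preimages under the projections defined by $f$ and $\omega$ which sends each trajectory to the corresponding one and satisfies $h\circ\Psi_t=\Omega_t\circ h$.
For both flows the area form is the product of the differentials of time and of the Hamiltonian.
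Hence a conjugacy preserves area and orientation, and satisfies $\omega\circ h=\zeta$.
We construct conjugacies locally and then glue them.

\emph{Case 1: an edge or a boundary vertex.}
Choose smooth arcs $J$ and $J'$ crossing each of the trajectories in question transversally and once, and parametrize them by the values $s$ of $\zeta$ and $\omega$ respectively.
Since the periods agree, $\Psi_tJ(s)\mapsto\Omega_tJ'(s)$ is a smooth conjugacy.

\emph{Case 2: an extremum.}
The extremum of $\zeta$ is non-degenerate, because $D^2\zeta=QD^2f$ at this point.
By the isochore Morse lemma~\cite{CV}, near a non-degenerate extremum a smooth function has the form $u(x^2+y^2)$ in some smooth coordinates in which the area form is $dx\wedge dy$.
The function $u$ is determined by the areas enclosed by the level curves, so it is the same for $\zeta$ and $\omega$.
Identifying the two charts we get a smooth conjugacy.

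\emph{Case 3: a separatrix.}
Let $c$ be the value of $\zeta$ on it.
Choose short arcs $J_1,J_2$ transversal to its two loops and parametrized by $s=\zeta-c\in[-s_0,s_0]$.
Choose similar arcs $J'_1,J'_2$ for $\omega$.
For one sign of $s$, say for $s>0$, the points $J_1(s)$ and $J_2(s)$ lie on the same trajectory.
Let $T(s)$ be its $\Psi$-period and $\tau(s)\in(0,T(s))$ the time from $J_1(s)$ to $J_2(s)$.
Define $\tau'(s)$ in the same way for $\Omega$.

Each of the two parts into which $J_1(s)$ and $J_2(s)$ cut the trajectory passes near the saddle once.
By Lemma~\ref{lm:saddle}(2), the difference of their $\Phi^f$-times has a finite limit as $s\to0$.
Dividing by $Q$, we see that $2\tau-T$ has a finite limit.
The same is true for $2\tau'-T$.
Hence $\tau-\tau'$ extends to a continuous function $\xi$ on $[-s_0,s_0]$.

Replace $J'_2(s)$ by its shift $\Omega_{\xi(s)}J'_2(s)$.
After that $\tau'=\tau$.
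So two triples $(i,t,s)$ give the same point $\Psi_tJ_i(s)$ if and only if they give the same point $\Omega_tJ'_i(s)$.
Both parametrizations are local homeomorphisms.
Therefore
$$\Psi_tJ_i(s)\mapsto\Omega_tJ_i'(s)$$
is a homeomorphism between compact invariant neighbourhoods of the separatrices with the saddles removed.
It extends to the one-point compactifications, that is, to the saddles.

\emph{Gluing.}
Let $h_e$ be the conjugacy of Case 1 over an open edge $e$.
Near each end of $e$, the conjugacy constructed at the vertex differs from $h_e$ by a shift:
it has the form $x\mapsto\Omega_{\xi(\zeta(x))}h_e(x)$ for a continuous function $\xi$ of one variable.
This function is smooth unless the vertex is a separatrix.
Extend these two shift functions to one function on all of $e$, smoothly if $n=0$.
The same formula then gives a conjugacy over $e$ which agrees near the ends with those at the vertices.
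Doing so for all edges we obtain the required homeomorphism $h$ of $M$.
For $n=0$ it is a diffeomorphism.
\end{proof}

\section{The corrected equation}\label{sect:equation}

For $n\geq1$ the system~\eqref{equ:orbit} is overdetermined.
We replace it by a single equation that can always be solved.

Let $\bar Y$ be the function $Y$ for the pair $(\baf,\bom)$.
For this pair $Q=|q|$, and~\eqref{equ:DR} becomes
\begin{equation}\label{equ:DR-base}
DR_{\baf,\bom}(\varphi,v)=|q|(1-P)\varphi+Pv+\bar Y\cdot\bigl(dL_{\baf}(\varphi)-dL_{\bom}(v)\bigr).
\end{equation}
The operator $K$ is compact on $L^4$.
By (iii) of Definition~\ref{defn:nondeg}, $1-K$ is therefore invertible on $L^4$.
Put $H=dL_{\baf}\circ\eps G:L^4\to\RRR^{2n}$.
For a smooth map $X:M\to\RRR^{2n}$ consider the compact operator
$$\widetilde K\zeta=K\zeta+(\bar Y-X)\cdot H\zeta.$$
We fix $X$ so close to $\bar Y$ in $L^4$ that $1-\widetilde K$ is invertible and
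\begin{equation}\label{equ:X-choice}
\bigl|H(1-\widetilde K)^{-1}\bigl((\bar Y-X)\cdot\xi\bigr)\bigr|\leq|\xi|/2\qquad\text{for all }\xi\in\RRR^{2n}.
\end{equation}
The corrected equation is $\zeta=N(\zeta,\omega)$, where
$$N(\zeta,\omega)=R(f_\zeta,\omega)-X\cdot\bigl(L(f_\zeta)-L(\omega)\bigr).$$
We solve it in the convex set
$$\BB=\{\zeta\in W^{1,\infty}(M)\mid\|\nabla\zeta\|_\infty\leq\Lambda+1,\ \|\zeta-\bom\|_{L^4}\leq\delta\},$$
endowed with the $L^4$ metric.
This set contains $\bom$ and is compact in $C^\alpha$ for every $\alpha<1$.
So its topology coincides with the $C^\alpha$ topology, and $\zeta\mapsto f_\zeta$ is continuous from $\BB$ to $C^{2,\alpha}$.
In particular, $f_\zeta\in\NN'$ for all $\zeta\in\BB$ if $\delta$ is small.

\begin{prop}\label{pr:sigma}
There are $\delta>0$ and an open ball $\UU\subset\NN''$ centered at $\bom$ with the following properties.

{\rm(1)} For every $\omega\in\UU$ the equation $\zeta=N(\zeta,\omega)$ has a unique solution $\sigma(\omega)\in\BB$, and $\sigma(\bom)=\bom$.

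{\rm(2)} If $\omega,\omega+v\in\UU$, then
\begin{equation}\label{equ:sigma-Lip}
\|\sigma(\omega+v)-\sigma(\omega)\|_\infty\leq C\Bigl(\|v\|_\infty+\max_{0\leq t\leq1}|dL_{\omega+tv}(v)|\Bigr).
\end{equation}

{\rm(3)} The map
$$\Xi:\UU\to\RRR^{2n},\qquad\Xi(\omega)=L(f_{\sigma(\omega)})-L(\omega),$$
is of class $C^1$.
There is a $2n$-dimensional subspace $E\subset C^\infty_\partial$ on which $d\Xi_\omega$ is an isomorphism for all $\omega\in\UU$.
\end{prop}
\begin{proof}
By Proposition~\ref{pr:R} and Lemma~\ref{lm:areas}, the increment of $N$ along a segment in $\BB\times\NN''$ with direction $(\eta,v)$ is the integral of $D_1N\,\eta+D_2N\,v$, where
\begin{align*}
D_1N\,\eta&=DR_{f_\zeta,\omega}(\eps G\eta,0)-X\cdot dL_{f_\zeta}(\eps G\eta),\\
D_2N\,v&=DR_{f_\zeta,\omega}(0,v)+X\cdot dL_\omega(v).
\end{align*}
The operators $DR$ and $dL$ on $C^1$ are uniformly bounded and strongly continuous in $(\zeta,\omega)$.
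The maps $G:L^4\to C^1$ and $C^2\to C^1$ are compact.
Hence $D_1N:L^4\to L^4$ and $D_2N:C^2_\partial\to L^4$ depend continuously on $(\zeta,\omega)$ in the operator norms.
By~\eqref{equ:DR-base}, at the point $(\bom,\bom)$ we have
\begin{equation}\label{equ:DN-base}
D_1N=\widetilde K,\qquad D_2N\,v=Pv-(\bar Y-X)\cdot dL_{\bom}(v).
\end{equation}

(1) The operator $\widetilde K$ need not preserve Lipschitz functions, so we replace it by an approximation.
Since it is compact, there is an operator $K_0$ of finite rank on $L^4$, with smooth functions as values, such that $1-K_0$ is invertible and
$\|(1-K_0)^{-1}(\widetilde K-K_0)\|<1/4$.
For small $\delta$ and $\UU$ we then have
\begin{equation}\label{equ:contraction}
\|(1-K_0)^{-1}(D_1N-K_0)\|\leq1/2\quad\text{on }\BB\times\UU.
\end{equation}
Write $N=N(\zeta,\omega)$ and put
$$S_\omega(\zeta)=\zeta+(1-K_0)^{-1}(N-\zeta)=N+K_0(1-K_0)^{-1}(N-\zeta).$$
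The fixed points of $S_\omega$ are the solutions of $\zeta=N$.
By the first expression and~\eqref{equ:contraction}, $S_\omega$ is $\frac12$-Lipschitz in $L^4$.
By the second one,
$$\|\nabla S_\omega(\zeta)\|_\infty\leq\Lambda+C\,|L(f_\zeta)-L(\omega)|+C\,\|N-\zeta\|_{L^4}.$$
The last two terms are continuous and vanish at $(\bom,\bom)$.
So the right-hand side is at most $\Lambda+1$ when $\delta$ and $\UU$ are small.
Now fix $\delta$ and shrink $\UU$ so that $\|S_\omega(\bom)-\bom\|_{L^4}\leq\delta/2$.
Then $S_\omega$ is a contraction of $\BB$ into itself, which proves (1).

(2) Let $\eta=\sigma(\omega+v)-\sigma(\omega)$.
Then
\begin{equation}\label{equ:increment}
\eta=A_1\eta+A_2v,
\end{equation}
where $A_i$ is the average of $D_iN$ over the segment from $(\sigma(\omega),\omega)$ to $(\sigma(\omega+v),\omega+v)$.
By~\eqref{equ:contraction}, $1-A_1$ has a uniformly bounded inverse on $L^4$.
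By~\eqref{equ:DR-bound}, $\|A_2v\|_\infty$ is bounded by the right-hand side of~\eqref{equ:sigma-Lip}, and hence so is $\|\eta\|_{L^4}$.
Again by~\eqref{equ:DR-bound}, $A_1$ is uniformly bounded from $L^4$ to $L^\infty$.
So~\eqref{equ:increment} gives~\eqref{equ:sigma-Lip}.

(3) By (2), $\sigma:\UU\to\BB$ is continuous.
Then~\eqref{equ:increment} shows that $\sigma:\UU\to L^4$ is of class $C^1$, with $d\sigma=(1-D_1N)^{-1}D_2N$.
The increment of $L(f_\zeta)$ along a segment in $\BB$ is the integral of $dL_{f_\zeta}\circ\eps G$, and this operator on $L^4$ is norm continuous in $\zeta\in\BB$.
Hence $\Xi$ is of class $C^1$.
By~\eqref{equ:DN-base},
$$d\Xi_{\bom}(v)=H(1-\widetilde K)^{-1}\bigl(Pv-(\bar Y-X)\cdot dL_{\bom}(v)\bigr)-dL_{\bom}(v).$$
Since $\|Pv\|_{L^4}\leq\|v\|_{L^4}$, we get from~\eqref{equ:X-choice}
\begin{equation}\label{equ:dXi}
|d\Xi_{\bom}(v)+dL_{\bom}(v)|\leq C\|v\|_{L^4}+\tfrac12|dL_{\bom}(v)|.
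\end{equation}

For each $i$ take a smooth function $v_i$ supported near a short regular arc of the $i$-th loop of $\bom$.
By~\eqref{equ:dL} we can choose it so that $dL_{\bom}(v_i)$ is the $i$-th basis vector of $\RRR^{2n}$.
This condition involves only the values of $v_i$ on the arc.
So by making the support thin we can make $\|v_i\|_{L^4}$ as small as we wish.
Then by~\eqref{equ:dXi}, $d\Xi_{\bom}$ is an isomorphism on the span $E$ of the $v_i$.
After shrinking $\UU$, the same holds for all $d\Xi_\omega$.
\end{proof}

\section{Proof of Theorems~\ref{th:no-saddles} and~\ref{th:saddles}}\label{sect:proof12}

Choose an open neighbourhood $\VV$ of $\bpsi$ in $C^2_\partial$ such that every $\psi\in\VV$ satisfies
$$\eps\psi\in\NN',\qquad\|\Delta\psi-\bom\|_\infty<\delta_0,\qquad\|\Delta\psi-\bom\|_{L^4}\leq\delta.$$
Then shrink $\UU$ so that $\psi_{\sigma(\omega)}\in\VV$ for all $\omega\in\UU$.

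Let $\omega\in\UU$ be smooth.
Suppose that $\zeta\in\OrbH(\omega)$ is steady and $\psi_\zeta\in\VV$.
By Proposition~\ref{pr:orbit} it satisfies~\eqref{equ:orbit}.
Hence $\|\nabla\zeta\|_\infty\leq\Lambda$, so $\zeta\in\BB$, and $\zeta=N(\zeta,\omega)$.
Therefore $\zeta=\sigma(\omega)$ and $\Xi(\omega)=0$.

Conversely, if $\Xi(\omega)=0$, then the correcting term in $N$ vanishes and $\sigma(\omega)$ satisfies~\eqref{equ:orbit}.
By Proposition~\ref{pr:orbit} it is a steady element of $\OrbH(\omega)$ of the required regularity.

\smallskip
\emph{The case $n\geq1$.}
We have just proved (1) and (2) of Theorem~\ref{th:saddles}.
By Proposition~\ref{pr:sigma}(3) and the implicit function theorem, $\Xi^{-1}(0)$ is locally the graph of a $C^1$ map from a closed complement of $E$ in $C^2_\partial$ to $E$.
Since $E$ consists of smooth functions, $\ZZ$ is locally the graph of the restriction of this map to smooth functions.
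This proves (3).

\smallskip
\emph{The case $n=0$.}
Now the condition $\Xi(\omega)=0$ is empty.
So for every smooth $\omega\in\UU$ the function $\sigma(\omega)$ is the unique steady element of $\OrbH(\omega)$ with stream function in $\VV$.
It lies in $\Orb(\omega)$ by Proposition~\ref{pr:orbit}.

Let $\omega_j\to\omega$ in $C^\infty$.
Then $\sigma(\omega_j)\to\sigma(\omega)$ uniformly by~\eqref{equ:sigma-Lip}, and this sequence is bounded in every $C^k$ by Proposition~\ref{pr:smooth}.
Hence it converges in $C^\infty$.

Finally, let $\WW$ be the set of smooth $\omega\in\UU$ such that $\psi_\omega\in\VV$ and $\sigma(\omega)\in\UU$.
It is an open neighbourhood of $\bom$ in $C^\infty_\partial$.
For $\omega\in\WW$ uniqueness gives $\sigma(\sigma(\omega))=\sigma(\omega)$.
So $\sigma(\omega)\in\WW$, and it is the only steady point of $\Orb(\omega)\cap\WW$.
\qed

\section{Proof of Theorem~\ref{th:sharp}}\label{sect:proof3}

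Fix one loop, its saddle $z$, and the edge adjacent to this loop alone.
To simplify notation, suppose that the trajectories of this edge pass the saddle along the graphs $x=x_+(y,s)$, $s>0$, of Lemma~\ref{lm:saddle}.
The other positions are treated in the same way.
Let $f\in\NN\cap C^{2,\alpha}$.
By Lemma~\ref{lm:saddle}(2), the period on the level $f(z)+s$ satisfies
\begin{equation}\label{equ:beta}
\lambda_fT_f=\log(\lambda_f/s)+\beta(f)+o(1)\quad\text{as }s\to0,
\end{equation}
where
\begin{equation}\label{equ:beta-formula}
\beta(f)=\log(2\rho^2)+I_+(f)+\lambda_f\,t_{\mathrm{out}}(f)
\end{equation}
and $t_{\mathrm{out}}(f)$ is the time that the loop spends outside the rectangle $\Pi$.

\begin{lem}\label{lm:beta-equal}
If $\omega\in\ZZ$ and $\zeta=\sigma(\omega)\in C^{1,\alpha}$ for some $\alpha\in(0,1)$, then $\beta(\omega)=\beta(f_\zeta)$.
\end{lem}
\begin{proof}
Put $f=f_\zeta$.
The function $Q=|\nabla\zeta|/|\nabla f|$ is H\"older continuous near a regular point of the loop.
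By~\eqref{equ:Q-limit}, on the level $f(z)+s$ we have $Q=Q_0+O(s^\alpha)$ with $Q_0=\lambda_\omega/\lambda_f$.
Since $d\zeta=Q\,df$, the corresponding level of $\omega$ differs from the critical one by $s'=Q_0s\,(1+O(s^\alpha))$.
Therefore
\begin{align*}
\lambda_fT_f=\lambda_fQ\,T_\omega
&=(1+O(s^\alpha))\bigl(\log(\lambda_\omega/s')+\beta(\omega)+o(1)\bigr)\\
&=\log(\lambda_f/s)+\beta(\omega)+o(1).
\end{align*}
It remains to compare this with~\eqref{equ:beta}.
\end{proof}

\begin{lem}\label{lm:beta-Holder}
Let $0<\kappa<\alpha^2<1$.
On every subset of $\NN'$ or of $\NN''$ that is bounded in $C^{2,\alpha}$ we have
$|\beta(f_1)-\beta(f_0)|\leq C\|f_1-f_0\|_{C^2}^{\kappa}$.
\end{lem}
\begin{proof}
We may assume that $d=\|f_1-f_0\|_{C^2}$ is small.
Put $d'=d^{\alpha^2}$.
The saddles of $f_0$ and $f_1$ differ by $O(d)$.
Hence the Hessians at the saddles, the numbers $\lambda$, and the affine charts of Section~\ref{subsect:saddle} differ by $O(d^\alpha)$.
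Let $F_i$ be $f_i$ minus its critical value, written in its own chart.
Then $D^2(F_1-F_0)=O(d')$ on $\Pi$, whence
$$|F_1-F_0|\leq Cd'|w|^2,\qquad|\nabla(F_1-F_0)|\leq Cd'|w|.$$
Between the graphs $x=x_+(y,0)$ of the two functions we have $|\partial_xF_i|\asymp|w|\asymp|y|$.
So these graphs differ by $O(d'|y|)$, and the integrands of $I_+(f_0)$ and $I_+(f_1)$ differ by $O(d'/|y|)$.
Each of these integrands is also $O(|y|^{\alpha-1})$.
Using the first bound for $|y|^\alpha\geq d'$ and the second one elsewhere, we get
$$|I_+(f_1)-I_+(f_0)|\leq Cd'\log(1/d')\leq Cd^\kappa.$$
The loops leave and enter the rectangles transversally, at points that differ by $O(d')$, and the two vector fields differ by $O(d)$ in $C^1$.
Hence the times $t_{\mathrm{out}}$ differ by $O(d')$.
Now apply~\eqref{equ:beta-formula}.
\end{proof}

The functions $f_\zeta$, $\zeta\in\BB$, are bounded in $C^{2,\alpha}$ for every $\alpha<1$.
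Moreover, by interpolation with the Lipschitz bound,
$$\|f_{\zeta_1}-f_{\zeta_0}\|_{C^2}\leq C\|\zeta_1-\zeta_0\|_{C^{\nu}}\leq C\|\zeta_1-\zeta_0\|_\infty^{1-\nu}$$
for every $\nu\in(0,1)$.
So Lemma~\ref{lm:beta-Holder} gives, for every $\kappa\in(0,1)$,
\begin{equation}\label{equ:beta-zeta}
|\beta(f_{\zeta_1})-\beta(f_{\zeta_0})|\leq C_\kappa\|\zeta_1-\zeta_0\|_\infty^\kappa,\qquad\zeta_0,\zeta_1\in\BB.
\end{equation}
Consequently the function
$$\Theta(\omega)=\beta(\omega)-\beta(f_{\sigma(\omega)})$$
is continuous on $\ZZ$.
By Lemma~\ref{lm:beta-equal}, if $\Theta(\omega)\neq0$, then $\sigma(\omega)$ belongs to no $C^{1,\alpha}$.
In that case $\sigma(\omega)\notin\Orb(\omega)$, and the last statement of the theorem follows from the uniqueness in Theorem~\ref{th:saddles}.
So it suffices to show that the open set $\{\Theta\neq0\}$ is dense in $\ZZ$.

Let $\omega\in\ZZ$ and $\Theta(\omega)=0$.
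Fix an integer $k\geq3$.
Near a point of the loop lying outside $\Pi$ choose coordinates $(t,s)$, where $t$ is the time of $\Phi^\omega$ and $s=\omega-\omega(z)$.
Let $\chi\geq0$ be a non-zero smooth function with small support, and let $\chi_1$ be a compactly supported smooth function with $\chi_1(s)=s$ near $0$.
For small $\eta>0$ put
$$v=\eta^{k+1}\chi(t)\,\chi_1(s/\eta).$$
Then $\|v\|_{C^k}=O(\eta)$ and $\|v\|_\infty=O(\eta^{k+1})$.

All functions on the segment from $\omega$ to $\omega+v$ have the same separatrices and coincide on $\Pi$.
In particular, $L$ is constant on this segment.
On the loop the flow of $\omega+v$ satisfies $\dot t=1+\eta^k\chi(t)$.
So by~\eqref{equ:beta-formula},
\begin{equation}\label{equ:beta-change}
\beta(\omega+v)-\beta(\omega)=-\lambda_\omega\,\eta^k\int\chi\,dt+O(\eta^{2k}).
\end{equation}

On the other hand, \eqref{equ:sigma-Lip} gives $\|\sigma(\omega+v)-\sigma(\omega)\|_\infty=O(\eta^{k+1})$, and hence $\Xi(\omega+v)=O(\eta^{k+1})$.
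By Proposition~\ref{pr:sigma}(3) and the implicit function theorem there is $v'\in E$ of size $O(\eta^{k+1})$ such that $\omega'=\omega+v+v'\in\ZZ$.
Using~\eqref{equ:sigma-Lip} once more we get $\|\sigma(\omega')-\sigma(\omega)\|_\infty=O(\eta^{k+1})$.

Take $\kappa\in(\frac{k}{k+1},1)$.
The functions $\omega+v$ and $\omega'$ are bounded in $C^3$.
By Lemma~\ref{lm:beta-Holder} and~\eqref{equ:beta-zeta}, both differences
$$\beta(\omega')-\beta(\omega+v)\qquad\text{and}\qquad\beta(f_{\sigma(\omega')})-\beta(f_{\sigma(\omega)})$$
are $o(\eta^k)$.
Together with~\eqref{equ:beta-change} this gives $\Theta(\omega')\neq0$ for small $\eta$.
Since $\omega'\to\omega$ in $C^k$ as $\eta\to0$ and $k$ is arbitrary, the theorem is proved.
\qed

\section{Appendix. Smoothness outside the separatrices}\label{sect:appendix}

\begin{prop}\label{pr:smooth}
Let $0<\alpha<1$, let $\omega\in\NN''$ be smooth, and let $f\in\NN'\cap C^{2,\alpha}$ satisfy $\Delta f=\eps R(f,\omega)$.
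Then $f$ is smooth outside its separatrices.
If $n=0$, then each norm $\|f\|_{C^k}$ is bounded in terms of $\|f\|_{C^{2,\alpha}}$ and finitely many derivatives of $\omega$.
\end{prop}

We need two lemmas.

\begin{lem}\label{lm:area-smooth}
Let $g$ be a smooth function with a non-degenerate minimum $g(0)=0$.
Then the area of $\{g<s\}$ near $0$ is a smooth function of $s\in[0,s_0]$ with positive derivative.
\end{lem}
\begin{proof}
By the Morse lemma, $g=|\xi|^2$ in coordinates in which the area element is $j(\xi)\,d\xi$, $j>0$.
The area equals $s\int_{|\xi|<1}j(\sqrt s\,\xi)\,d\xi$.
The integral is a smooth even function of $\sqrt s$, and hence a smooth function of $s$.
\end{proof}

The second lemma is a case of the pointwise estimates of A.~Calder\'on and A.~Zygmund~\cite{CZ}.
We include its short proof.

\begin{lem}\label{lm:pointwise}
Let $f$ be a $C^2$ function near $0\in\RRR^2$.
If $\Delta f$ differs from a polynomial by $O(|x|^{k+\alpha})$, where $k\geq0$ is an integer and $0<\alpha<1$, then $f$ differs from a polynomial by $O(|x|^{k+2+\alpha})$.
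\end{lem}
\begin{proof}
Subtracting a polynomial from $f$, we may assume that $g=\Delta f=O(|x|^{k+\alpha})$ on a disk $D$ centered at $0$.
Let $E(x,y)$ be $\frac1{2\pi}\log|x-y|$ minus its Taylor polynomial of degree $k+2$ in $x$ at $x=0$.
This polynomial is harmonic in $x$, and its coefficients are $O(|y|^{-k-2})$, so they are integrable against $g$.
Hence $u(x)=\int_DE(x,y)g(y)\,dy$ satisfies $\Delta u=g$.

For $|y|\geq2|x|$ we have $|E|\leq C(|x|/|y|)^{k+3}$.
For $|y|\leq2|x|$ we have
$$|E|\leq\bigl|\log(|x-y|/|y|)\bigr|+C(|x|/|y|)^{k+2}.$$
Integration gives $u=O(|x|^{k+2+\alpha})$.
The difference $f-u$ is harmonic, and we take its Taylor polynomial of degree $k+2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:smooth}]
By Lemma~\ref{lm:area-smooth}, each function $\omega_e^*$ is smooth on $[0,1]$ except at the ends corresponding to separatrices.

\emph{Step 1: regular trajectories.}
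Consider a compact annulus filled with closed trajectories, possibly adjacent to $\partial M$.
Suppose that $f\in C^{k,\alpha}$ on it, $k\geq2$.
Choose a smooth angular coordinate $\vartheta$ whose level curves are transversal to the trajectories.
Then $(\vartheta,f)$ is a $C^{k,\alpha}$ chart.
The Jacobian of its inverse is of class $C^{k-1,\alpha}$, and the integral of this Jacobian with respect to $\vartheta$ is $\pm T_f$.
Since $da_f=T_f\,df$, the functions $\theta_f$ and $R(f,\omega)=\omega_e^*\circ\theta_f$ are of class $C^{k,\alpha}$.
By the interior and boundary Schauder estimates, $f\in C^{k+2,\alpha}$ on a slightly smaller annulus, up to $\partial M$.
By induction $f$ is smooth outside the separatrices and the extrema.

\emph{Step 2: derivatives near an extremum.}
Place the extremum at $0$.
Changing the sign of $f$ and subtracting a constant, we may assume that it is a minimum and $f(0)=0$.
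Near $0$ the equation reads
$$\Delta f=u\circ A_f,$$
where $A_f(x)$ is the area enclosed by the trajectory of $x$, and $u$ is smooth up to $0$.
The functions $f^{r}(x)=r^{-2}f(rx)$ satisfy $\Delta f^r=u(r^2A_{f^r})$.
On each fixed disk they are bounded in $C^{2,\alpha}$ and converge in $C^2$ to a positive definite quadratic form as $r\to0$.
So Step 1 applies to them uniformly on an annulus containing the unit circle.
It gives
\begin{equation}\label{equ:symbol}
|D^jf(x)|\leq C_j|x|^{2-j},\qquad j\geq0.
\end{equation}

\emph{Step 3: Taylor expansion.}
We claim that for each even $k\geq2$ there is a polynomial $p_k$ with $f-p_k=O(|x|^{k+\alpha})$.
For $k=2$ this holds since $f\in C^{2,\alpha}$.
Suppose that $p=p_k$ is found.
It has the same $2$-jet at $0$ as $f$, so $A_p$ is smooth near $0$ by Lemma~\ref{lm:area-smooth}.

Near $0$ the sets $\{f<f(x)\}$ and $\{p<p(x)\}$ lie in a disk of radius $C|x|$.
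On this disk $|f-p|\leq\eta$, where $\eta=C'|x|^{k+\alpha}$.
Therefore
$$\{p<p(x)-2\eta\}\subset\{f<f(x)\}\subset\{p<p(x)+2\eta\}.$$
The area of $\{p<s\}$ is a Lipschitz function of $s$, whence $A_f-A_p=O(|x|^{k+\alpha})$.
Thus $\Delta f$ differs from the smooth function $u\circ A_p$, and so from a polynomial, by $O(|x|^{k+\alpha})$.
Lemma~\ref{lm:pointwise} now provides $p_{k+2}$.

\emph{Step 4: interpolation.}
The function $g=f-p_k$ satisfies~\eqref{equ:symbol} and $|g|\leq C|x|^k$.
Rescale the disk of radius $|x|/2$ about $x$ to the unit disk and apply the inequality
$\|g\|_{C^j}\leq C\|g\|_{C^0}^{1/2}\|g\|_{C^{2j}}^{1/2}$.
We get
$$|D^jg(x)|\leq C|x|^{k/2+1-j}.$$
So all derivatives of $g$ of order at most $k/2$ tend to $0$ at the origin, and $f\in C^{k/2}$ near it.
Since $k$ is arbitrary, $f$ is smooth.

If $n=0$, then finitely many of the neighbourhoods considered above cover $M$.
The constants in each step depend only on $\NN$, on $\|f\|_{C^{2,\alpha}}$, and on finitely many derivatives of $\omega$.
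This proves the last statement.
\end{proof}

\end{document}
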